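\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hel}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}[1][Proof]{\noindent\textbf{#1.\ }}{\quad$\blacksquare$\medskip}

\title{\bf A nonlinear energy principle for magnetohydrostatic equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove three results on the static equilibria of three-dimensional ideal incompressible magnetohydrodynamics, a Poisson system with too few Casimirs for the energy-Casimir method. First, an equilibrium with sheared flux surfaces in a toroidal shell is Lyapunov stable in the energy norm if it satisfies the strict linear energy principle and one pointwise inequality, the flux tube condition. The perturbations need have no symmetry and may break the flux surfaces, and the estimate holds for as long as the solution is smooth. Second, the criterion is sharp. For long annular screw pinches, marginal cases aside, the two conditions are necessary and sufficient for the equilibrium to be a local minimum of the energy on its orbit. The infinitesimal form of the flux tube condition is then Suydam's criterion. Third, the linking of individual field lines yields approximate conservation laws that are finer than the generalized helicities. These are what make the criterion sharp.
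\end{abstract}

\section{Introduction}

Since Lagrange and Dirichlet, the usual way to show that an equilibrium of a conservative system is stable has been to show that it minimizes a conserved quantity. Arnold~\cite{arnold} extended the idea to Poisson systems by adding Casimir functions to the energy, and Holm, Marsden, Ratiu and Weinstein~\cite{hmrw} applied it to many models of fluids and plasmas. The method fails when Casimirs are scarce. In finite dimensions, Patrick, Roberts and Wulff~\cite{prw} replace them by the topology of the space of symplectic leaves. Ortega, Planas-Bielsa and Ratiu~\cite{opr} use sub-Casimirs, which are conserved only on a Poisson submanifold and give stability only inside it. They also ask when Casimirs can do the work of the topological method.

Our subject is three-dimensional ideal magnetohydrodynamics (MHD), where the scarcity is extreme. On a closed manifold its regular integral Casimirs are generated by two helicities~\cite{kpy}. These give the stability of the fields that minimize energy at fixed helicity~\cite{woltjer,taylor,abe}, but such fields confine no pressure. Other equilibria have been treated under symmetric perturbations, for which many more Casimirs exist~\cite{hmrw,abe,amp}. For general perturbations the tool in use is the linear energy principle $\delta W>0$ of Bernstein, Frieman, Kruskal and Kulsrud~\cite{bfkk}. For the cylindrical pinch it reduces to the criteria of Suydam~\cite{suydam} and Newcomb~\cite{newcomb}. Its nonlinear meaning has been unclear. It has been argued formally to be a nonlinear criterion as well~\cite{isichenko}, while asymptotic models predict that a linearly stable plasma can release energy through the finite displacement of thin flux tubes~\cite{cchw,hcbw}.

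The first main result, Theorem~\ref{main}, passes from the linear energy principle to Lyapunov stability. The only further hypothesis is a pointwise inequality, which plays the role of the Weierstrass condition in the calculus of variations. The proof combines the two finite-dimensional ideas above. Fields that have a flux function carry many sub-Casimirs, namely the fluxes and generalized helicities of~\cite{kk,bd}. A generic perturbation destroys the flux function, but its KAM tori keep these quantities almost constant for all time. KAM tori were used as barriers in the existence theory of equilibria by Bruno and Laurence~\cite{bl}.

The second main result, Theorem~\ref{pinch}, shows that the criterion is the right one. For long annular screw pinches it characterizes the local minima of the energy, up to marginal cases. It rests on a necessary condition valid in any geometry, Theorem~\ref{necessary}, which is a rigorous form of the flux tube picture of Cowley {\it et al.}~\cite{cchw}. The other examples in Section~\ref{examples} show that the flux tube condition holds automatically when the pressure gradient is small, and that all sheared plane current sheets are stable.

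The last section is topological. The helicity of two layers of plasma is conserved, and its change is essentially a sum of two terms, one for the excursions of each layer through the other. We prove that each term is negligible by itself. The proof uses the linking of single pairs of field lines, in the spirit of~\cite{ak,fh}, and the maximal ergodic theorem.

The results have the following limits. Like those of~\cite{hmrw}, the estimates hold for as long as the solution is smooth. The plasma is incompressible and fills a shell, so there is no magnetic axis. Necessity refers to minimality of the energy; no dynamical instability is claimed. We now fix the terminology.

\smallskip
\noindent{\bf Ideal MHD.} Let $M$ be an oriented Riemannian manifold diffeomorphic to $[0,1]\times\mathbb T^2$, where $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. An example is the region between two nested tori in $\mathbb R^3$. A vector field is {\bfi admissible} if it is smooth, divergence free, and tangent to the two walls. The equations for an admissible velocity $u$ and magnetic field $B$ are
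\[
\partial_tu+\nabla_uu+\nabla q=\curl B\times B,\qquad \partial_tB=\curl(u\times B).
\]
Smooth solutions conserve $\frac12\|u\|^2+E(B)$, where $E(B)=\frac12\|B\|^2$ and $\|\cdot\|$ is the $L^2$ norm. They satisfy $B(t)=\Phi_{t*}B(0)$, where $\Phi_t$ is the flow of $u$. Let $\mathcal D$ be the group of volume preserving diffeomorphisms of $M$ that are isotopic to the identity. The {\bfi orbit} of $B$ is $\{\Phi_*B\mid\Phi\in\mathcal D\}$.

\smallskip
\noindent{\bf Sheared equilibria.} An admissible field $B_0$ is an equilibrium, with $u=0$, if $\curl B_0\times B_0=\nabla p$. Equivalently, $i_{B_0}dB_0^\flat=dp$, or $\nabla_{B_0}B_0=\nabla\Pi$ with $\Pi=p+\frac12|B_0|^2$. We call it {\bfi sheared} if there are coordinates $x=(s,\theta)\in[0,1]\times\mathbb T^2$ in which the volume is a constant multiple of $dx=ds\wedge d\theta_1\wedge d\theta_2$ and
\[
B_0=b(s)\cdot\partial_\theta,\qquad \det(b,b')\ne0 .
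\]
If $p$ has no critical points and is constant on the walls, such Hamada coordinates always exist~\cite{hamada,ak}, and the only assumption is the inequality. The field lines are dense on a dense set of tori, so $p=p(s)$. With $b^\perp=(b_2,-b_1)$ we have $i_{B_0}dx=ds\wedge(b^\perp\cdot d\theta)$.

All integrals over $M$ are taken with respect to $dx$. The components of a vector field are written $V=(V^s,V^\theta)$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Stability of sheared equilibria}

Throughout, $B_0$ is a sheared equilibrium.

\subsection{Linear stability and the energy principle}

Let $\xi$ be admissible, with flow $\Phi_t$. The derivatives at $t=0$ of $\Phi_{t*}B_0$ and $s\circ\Phi_t^{-1}$ are
\[
v_\xi=(b\cdot\partial_\theta)\xi-\xi^s\,b'\cdot\partial_\theta,\qquad y_\xi=-\xi^s .
\]
Moreover $E(\Phi_{t*}B_0)=E(B_0)+t^2\,\delta W(\xi)+O(t^3)$, where
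\[
\delta W(\xi)=\frac12\int|v_\xi|^2+\langle\curl B_0,\xi\times v_\xi\rangle .
\]

\begin{definition}
The equilibrium satisfies the {\bfi strict energy principle} if $\delta W(\xi)\ge c\|v_\xi\|^2$ for all admissible $\xi$.
\end{definition}

Let $\mathcal T$ be the space of pairs $(v,y)$ in $L^2$, with $v$ a vector field and $y$ a function, such that
\begin{equation}\label{tangent}
\int df(v)=0,\qquad \int y\,df(B_0)=\int fv^s\qquad\text{for all }f\in C^\infty(M),
\end{equation}
and such that $y$ and $v^\theta$ have zero mean on almost every torus $s=\mathrm{const}$.

\begin{lemma}\label{density}
The pairs $(v_\xi,y_\xi)$ are dense in $\mathcal T$. If $(0,y)\in\mathcal T$, then $y=0$.
\end{lemma}

\begin{pf}
The pairs $(v_\xi,y_\xi)$ clearly belong to $\mathcal T$. It suffices to treat one Fourier mode $e^{2\pi i m\cdot\theta}$. The mode $m=0$ of an element of $\mathcal T$ vanishes. For $m\neq0$ put $\omega=2\pi m\cdot b$. Its zeros are simple, by the shear condition. For the Fourier coefficients, (\ref{tangent}) says that
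\[
v^s\in H^1_0(0,1),\qquad (v^s)'+2\pi i\,m\cdot v^\theta=0,\qquad v^s=-i\omega y .
\]
The last relation gives the second claim. It also forces $v^s$ to vanish at the zeros of $\omega$, since $y\in L^2$.

Let $U=\{0<s<1\mid\omega(s)\ne0\}$ and choose $f_j\in C_c^\infty(U)$ converging to $v^s$ in $H^1$. Put $\xi^s=f_j/(i\omega)$, and determine $m\cdot\xi^\theta$ from $\dv\xi=0$. Then $v_\xi^s=f_j\to v^s$ and $m\cdot v_\xi^\theta=-f_j'/(2\pi i)\to m\cdot v^\theta$. Hardy's inequality gives $y_\xi\to y$. The remaining component is
\[
m^\perp\cdot v_\xi^\theta=i\omega\,m^\perp\cdot\xi^\theta-\xi^s\,m^\perp\cdot b'.
\]
By the choice of $m^\perp\cdot\xi^\theta$ it can be made any element of $C_c^\infty(U)$.
\end{pf}

\subsection{Sub-Casimirs}

Let $\bar B$ be an admissible field, to be thought of as the initial field. Let $\bar\psi(x)$ be the supremum of $s$ on the line of $\bar B$ through $x$. This Borel function is constant on field lines. The {\bfi defect} of $\bar B$ is
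\[
\Delta=\sup|\bar B-B_0|+\sup|\bar\psi-s| .
\]

\begin{lemma}\label{kam}
$\Delta\to0$ as $\bar B\to B_0$ in $C^4$.
\end{lemma}

\begin{pf}
We use Moser's twist theorem~\cite{moser} in the form due to Herman~\cite{herman}. Suppose that a map of an annulus has the intersection property and is $C^4$ close to an integrable twist map. Then it has an invariant circle close to any given interior unperturbed circle whose rotation number is of constant type.

Given $\gamma>0$, choose a finite $\gamma$-dense set of interior levels $s$ at which $b_2\ne0$ and $b_1/b_2$ is of constant type. Near each level, the return map of $B_0$ to $\theta_2=0$ is an integrable twist map, and that of $\bar B$ is $C^4$ close to it. The latter has the intersection property, because $\bar B$ has no flux through any closed surface. So $\bar B$ has an invariant torus near each of these levels. Field lines cannot cross these tori or the walls, so $s$ varies by $O(\gamma)$ on each line.
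\end{pf}

A {\bfi state} of defect $\Delta$ is a pair $(B,\psi)=(\Phi_*\bar B,\bar\psi\circ\Phi^{-1})$ with $\Phi\in\mathcal D$. For a state we write
\[
\beta=B-B_0,\qquad \eta=\psi-s,\qquad \eps^2=\|\beta\|^2+\|\eta\|^2 .
\]
The pair $(B_0,s)$ is a state of defect zero. We always assume $\Delta\le1$. No constant below depends on $\Phi$.

We need a convenient formula for helicity. It uses the Euclidean vector operations of the coordinates $(s,\theta)$ on the cover $\tilde M=[0,1]\times\mathbb R^2$. Fix an even smooth function $\chi\ge0$ on $\mathbb R^2$, supported in the unit disc and with integral $1$. For $z=(z_0,z')\in\mathbb R\times\mathbb R^2$ put
\[
K(z)=z_0^{-3}\chi(z'/z_0)\,z\quad\text{if }z_0>0,\qquad K(z)=0\quad\text{otherwise}.
\]
Away from the origin $K$ is smooth and divergence free. For $L^2$ fields $X$ and $Y$ define
\[
A_Y(x)=\int_{\tilde M}Y(x')\times K(x-x')\,dx',\qquad \Hel(X,Y)=\int_MX\cdot A_Y .
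\]
The kernel is $O(|x-x'|^{-2})$ and vanishes for $|x-x'|>\sqrt2$. Hence $Y\mapsto A_Y$ is compact on $L^2$, and $\Hel$ is weakly sequentially continuous. In the variables $z=t(1,e)$,
\[
A_Y(x)=\int_{\mathbb R^2}\int_0^{s}Y\big(x-t(1,e)\big)\times(1,e)\,\chi(e)\,dt\,de .
\]
If $Y$ is admissible, this shows that $A_Y$ is a smooth one-form with $dA_Y=i_Ydx$ that vanishes on the wall $s=0$. Since $\int K\,dz'=(1,0,0)$ for $z_0>0$, we also have, for any $V$ and any function $w(s)$,
\begin{equation}\label{flat}
\Hel(V,wB_0)=\int V^\theta\cdot\int_0^swb^\perp d\tau,\qquad
\Hel(wB_0,V)=\int V^\theta\cdot\int_1^swb^\perp d\tau .
\end{equation}

\begin{lemma}\label{subcasimirs}
Let $w\in C^\infty[0,1]$ and $h\in C^\infty([0,1]\times M)$. Every state satisfies
\begin{align}
\int d_xh(\psi,x)(B)&=0,\label{c0}\\
\int w(\psi)&=\int w(s)+O(\Delta),\label{c1}\\
\int w(\psi)B^\theta&=\int w(s)b+O(\Delta),\label{c2}\\
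\Hel(w(\psi)B,B)&=\Hel(w(s)B_0,B_0)+O(\Delta).\label{c3}
\end{align}
\end{lemma}

\begin{pf}
The flow $\varphi_t$ of $B$ preserves $dx$ and $\psi$. So $\int h(\psi(x),\varphi_tx)\,dx$ is independent of $t$, which gives (\ref{c0}). The other three relations are obvious for $\Phi=\mathrm{id}$, and we claim that their left sides do not depend on $\Phi$. This is clear for (\ref{c1}). The forms $\Phi^*d\theta_j-d\theta_j$ are exact. So is $\Phi^*A_B-A_{\bar B}$, because it is closed and pulls back to zero on a wall. By (\ref{c0}), exact forms contribute nothing to (\ref{c2}) or (\ref{c3}).
\end{pf}

For a continuous function $k$ on $[0,1]^2$ define
\[
R_k=\int_M\Big(\int_\psi^sk(\psi,\tau)\,b^\perp(\tau)\,d\tau\Big)\cdot B^\theta .
\]
For $\tau$ between $\psi$ and $s$ we have $b^\perp(\tau)\cdot B^\theta=O(|\eta|+|\beta|)$. Therefore
\begin{equation}\label{rbound}
|R_k|\le C\eps^2\sup|k| .
\end{equation}

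\begin{lemma}\label{symmetric}
Let $k(\sigma,\tau)=\lambda(\sigma)+\lambda(\tau)$ with $\lambda$ smooth. Then
\[
R_k=-\Hel\big(\lambda(\psi)B-\lambda(s)B_0,\ \beta\big)+O(\Delta).
\]
\end{lemma}

\begin{pf}
Put $X_0=\lambda(s)B_0$ and $Z=\lambda(\psi)B-X_0$. By (\ref{c3}),
\[
\Hel(Z,B_0)+\Hel(X_0,\beta)+\Hel(Z,\beta)=O(\Delta).
\]
Let $a(s)=\int_0^sb^\perp$ and $a_\lambda(s)=\int_1^s\lambda b^\perp$. By (\ref{flat}) and (\ref{c2}),
\begin{align*}
\Hel(Z,B_0)&=\int\lambda(\psi)\big(a(s)-a(\psi)\big)\cdot B^\theta+O(\Delta),\\
\Hel(X_0,\beta)&=\int\big(a_\lambda(s)-a_\lambda(\psi)\big)\cdot B^\theta+O(\Delta).
\end{align*}
The two integrals add up to $R_k$.
\end{pf}

General kernels are not covered by these conservation laws. They are handled by the next proposition, which is proved in Section~\ref{topology} independently of the rest of the paper.

\begin{proposition}\label{linking}
Let $k$ be continuous and zero on the diagonal. Then $R_k=o(\eps^2)$ along every sequence of states with $\eps\to0$ and $\Delta\to0$.
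\end{proposition}

\subsection{Nonlinear stability}

A thin tube of plasma taken from the surface $s=\sigma$ carries the pressure $p(\sigma)$. In pressure balance with its surroundings at $x$, it has the field strength $n_\sigma(x)$ given by
\[
n_\sigma^2=2\big(\Pi-p(\sigma)\big)=|B_0|^2+2p(s)-2p(\sigma).
\]

\begin{definition}\label{tube}
The equilibrium satisfies the {\bfi flux tube condition} if there are one-forms $\Lambda_\sigma$ on $M$, depending smoothly on $\sigma\in[0,1]$, such that
\begin{description}
\item[(a)] $\Lambda_\sigma=B_0^\flat$ at the points where $s=\sigma$;
\item[(b)] $i_{B_0}d\Lambda_\sigma=0$;
\item[(c)] $|\Lambda_\sigma|^2\le n_\sigma^2-c(s-\sigma)^2$ on $M$.
\end{description}
\end{definition}

\begin{theorem}[Nonlinear energy principle]\label{main}
Let $B_0$ be a sheared equilibrium that satisfies the strict energy principle and the flux tube condition.
\begin{description}
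\item[(i)] There are $c,C,\eps_0>0$ such that every state with $\eps\le\eps_0$ satisfies
\[
E(B)-E(B_0)\ge c\,\eps^2-C\Delta .
\]
\item[(ii)] The equilibrium is Lyapunov stable in the following sense. For every $\gamma>0$ there is $\gamma'>0$ such that every smooth solution on an interval $[0,T)$, $T\le\infty$, with
\[
\|u(0)\|+\|B(0)-B_0\|_{C^4}<\gamma'
\]
satisfies $\|u(t)\|+\|B(t)-B_0\|<\gamma$ for all $t\in[0,T)$.
\end{description}
\end{theorem}

\begin{pf}
{\it Step 1: an identity for the energy.} By {\bf (b)}, $d\Lambda_\sigma=k\,i_{B_0}dx$ for a smooth function $k$. Both two-forms are closed, so $k$ is constant on field lines and $k=k(\sigma,s)$. Consequently
\[
\Lambda_\sigma=\Big(P(\sigma)+\int_\sigma^sk(\sigma,\tau)b^\perp(\tau)\,d\tau\Big)\cdot d\theta+d_xh(\sigma,x)
\]
with $P$ and $h$ smooth. By (\ref{c0}) and (\ref{c2}),
\[
\int\Lambda_\psi(B)=\int P(s)\cdot b+R_k+O(\Delta).
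\]
Applied to the state $(B_0,s)$, this formula and {\bf (a)} give $\int P(s)\cdot b=2E(B_0)$. Define
\[
e(x,\sigma,V)=\tfrac12|V^\flat-\Lambda_\sigma|^2+\tfrac12\big(n_\sigma^2-|\Lambda_\sigma|^2\big)
=\tfrac12|V|^2-\Lambda_\sigma(V)+\tfrac12n_\sigma^2 .
\]
By (\ref{c1}), $\int\frac12n_\psi^2=E(B_0)+O(\Delta)$. Hence $E(B)-E(B_0)=\int e(x,\psi,B)+R_k+O(\Delta)$. Put $\lambda(\sigma)=\frac12k(\sigma,\sigma)$ and $k_0=k-\lambda(\sigma)-\lambda(\tau)$, which vanishes on the diagonal. Lemma~\ref{symmetric} gives
\begin{equation}\label{identity}
E(B)-E(B_0)=\int e(x,\psi,B)-\Hel\big(\lambda(\psi)B-\lambda(s)B_0,\beta\big)+R_{k_0}+O(\Delta).
\end{equation}

{\it Step 2: the integrand.} By {\bf (a)}, $|\Lambda_\sigma-B_0^\flat|\le C|s-\sigma|$. Together with {\bf (c)} this gives a constant $c_1>0$ with
\begin{equation}\label{weierstrass}
e(x,s+\eta,B_0+\beta)\ge c_1(|\beta|^2+\eta^2).
\end{equation}
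The nonnegative function $n_\sigma^2-|\Lambda_\sigma|^2$ vanishes at $\sigma=s$. So Taylor's formula in $\sigma$ gives
\begin{equation}\label{taylor}
e(x,s+\eta,B_0+\beta)=e_2(x;\beta,\eta)+O\big(|\eta|(|\beta|^2+\eta^2)\big),
\end{equation}
where $e_2$ is a quadratic form in $(\beta,\eta)$ with smooth coefficients. By scaling, $e_2$ also satisfies (\ref{weierstrass}). Consider the continuous quadratic form on $L^2$
\[
Q(v,y)=\int e_2(x;v,y)-\Hel\big(\lambda(s)v+\lambda'(s)yB_0,\ v\big).
\]
Apply (\ref{identity}) to the states of defect zero generated by the flow of an admissible $\xi$. Dividing by $t^2$ and using Proposition~\ref{linking}, we find $\delta W(\xi)=Q(v_\xi,y_\xi)$. By Lemma~\ref{density} and the strict energy principle,
\begin{equation}\label{positive}
Q>0\quad\text{on }\mathcal T\setminus\{0\}.
\end{equation}

{\it Step 3: proof of {\bf (i)}.} Suppose that {\bf (i)} fails. Then there are states with $\eps_j\to0$ and
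\[
E(B_j)-E(B_0)<\eps_j^2/j-j\Delta_j ,\qquad j=1,2,\dots
\]
In particular $\eps_j>0$. By (\ref{identity}) and (\ref{rbound}) the left side is at least $-C\eps_j^2-C\Delta_j$. Hence $\Delta_j=o(\eps_j^2)$.

Put $(v_j,y_j)=(\beta_j,\eta_j)/\eps_j$. These are unit vectors in $L^2$, and we may assume that they converge weakly to some $(v,y)$. For smooth $w$,
\begin{equation}\label{weak}
\frac{w(\psi_j)-w(s)}{\eps_j}\rightharpoonup w'y,\qquad
\frac{w(\psi_j)B_j-w(s)B_0}{\eps_j}\rightharpoonup wv+w'yB_0
\end{equation}
weakly in $L^2$. Indeed, the left sides are bounded in $L^2$, and they differ from their linearizations by $O(\eps_j)$ in $L^1$.

We check that $(v,y)\in\mathcal T$. By (\ref{c1}), (\ref{c2}) and (\ref{weak}), $y$ and $v^\theta$ have zero mean on the tori. The first relation in (\ref{tangent}) is clear. By (\ref{c0}) with $h=\sigma f(x)$,
\[
\int\eta_j\,df(B_j)=-\int s\,df(B_j)=\int f\beta_j^s .
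\]
Dividing by $\eps_j$ and passing to the limit gives the second.

Let $S_j=\{|\eta_j|\le\eps_j^{1/2}\}$. Its complement has measure at most $\eps_j$, so $1_{S_j}(v_j,y_j)$ also converges weakly to $(v,y)$. The form $e_3(x;v,y)=e_2(x;v,y)-c_1(|v|^2+y^2)$ is nonnegative, so its integral is weakly lower semicontinuous. Using (\ref{weierstrass}) outside $S_j$ and (\ref{taylor}) on $S_j$, we get
\[
\liminf\ \eps_j^{-2}\int e(x,\psi_j,B_j)\ \ge\ c_1+\liminf\int_{S_j}e_3(x;v_j,y_j)\ \ge\ c_1+\int e_3(x;v,y).
\]
Now divide (\ref{identity}) by $\eps_j^2$. The term with $\Hel$ converges by (\ref{weak}), and $R_{k_0}=o(\eps_j^2)$ by Proposition~\ref{linking}. We obtain
\[
0\ge Q(v,y)+c_1\big(1-\|v\|^2-\|y\|^2\big).
\]
Both terms are nonnegative, so both vanish. By (\ref{positive}), $(v,y)=0$. Then the second term equals $c_1$, a contradiction.

{\it Step 4: proof of {\bf (ii)}.} Take $\bar B=B(0)$. The pairs $(B(t),\bar\psi\circ\Phi_t^{-1})$ are states with the same defect $\Delta$. The function $\eps(t)$ is continuous, $\eps(0)\le C\Delta$, and $E(\bar B)\le E(B_0)+C\Delta$. As long as $\eps(t)\le\eps_0$, part {\bf (i)} and conservation of energy give
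\[
\|u(t)\|^2+\eps(t)^2\le C\big(\|u(0)\|^2+\Delta\big).
\]
If the right side is small, this persists for all $t<T$ by continuity. Lemma~\ref{kam} completes the proof.
\end{pf}

\begin{remark}\label{remarks}\normalfont
{\bf (i)} The strict energy principle was used only through (\ref{positive}). The equations were used only through the transport of $B$ and the bound on the energy. So the theorem also holds in the presence of viscosity.

{\bf (ii)} Suppose that $b$ is injective. Then $B_0$ is a strict local minimum of $E$ on its orbit, in the $L^2$ topology. Indeed, for $\Delta=0$ the relations (\ref{c1}) and (\ref{c2}) give
\[
\int|b(\psi)-b(s)|^2=2\int b(\psi)\cdot\beta^\theta\le C\|\beta\|,
\]
so $\eps$ is small whenever $\|\beta\|$ is.

{\bf (iii)} In Step 3 the weak limit is controlled by the second variation and the remainder by a pointwise inequality. This division is familiar from the theory of strong local minima~\cite{gm}.
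\end{remark}

\subsection{A necessary condition}

A {\bfi flow box} is a relatively compact open subset of the interior of $M$ with coordinates $(a,t,y)\in D\times(-y_0,y_0)$, where $D$ is an open rectangle, in which $B_0=\partial_t$ and $dx=da\,dt\,dy$. Its {\bfi ribbon} is the surface $y=0$, which we identify with $D$. The {\bfi action} of a curve is
\[
S(\gamma)=\int\big(\tfrac12|\dot\gamma|^2+\Pi(\gamma)\big)\,dt .
\]

\begin{theorem}\label{necessary}
Let $\gamma_0(t)=(a_0,t)$ be a field line in the ribbon of a flow box. Let $\gamma$ be a smooth embedded curve in the ribbon that agrees with $\gamma_0$ for $t$ near the ends of its interval. If $S(\gamma)<S(\gamma_0)$, then there are $\Phi_h\in\mathcal D$, for small $h>0$, with
\[
\|\Phi_{h*}B_0-B_0\|^2=O(h),\qquad E(\Phi_{h*}B_0)=E(B_0)-ch+O(h^2).
\]
In particular, $B_0$ is not an $L^2$ local minimum of $E$ on its orbit.
\end{theorem}

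\begin{pf}
Two embedded arcs in a disc that agree near their ends are related by a compactly supported isotopy. So there is a smooth family $\phi_\nu$, $\nu\in\mathbb R$, of compactly supported diffeomorphisms of $D$ such that $\phi_\nu=\mathrm{id}$ for $|\nu|\ge1$ and $\phi_\nu\circ\gamma_0=\gamma$ for $|\nu|\le1-\tau$. For small $\tau$, the function
\[
G(a)=\int_{-1}^1\big[S(\phi_\nu(a,\cdot))-S((a,\cdot))\big]\,d\nu
\]
is negative at $a_0$. Choose a smooth bounded function $w(a)>0$, concentrated near $a_0$, with $\int wG\,da<0$. We also regard $w$ as a function of $q=(a,t)\in D$.

Write $y=h\,w(a)\nu$ and define
\[
\Phi_h(q,y)=\big(\phi_\nu(q),\,hY(\phi_\nu(q),\nu)\big),\qquad
Y(q,\nu)=-w(q)+\int_{-1}^\nu\frac{w}{\det D\phi_{\nu'}}\big(\phi_{\nu'}^{-1}q\big)\,d\nu' .
\]
The map $(q,\nu)\mapsto(q,y)$ has Jacobian $hw(q)$, and so does the map $(q,\nu)\mapsto\Phi_h(q,y)$. Thus $\Phi_h$ is a volume preserving diffeomorphism of $D\times\mathbb R$. It is the identity for $\nu\le-1$ and for $q$ near $\partial D$. For $\nu\ge1$ it is $(q,y)\mapsto(q,y+h\,m(q))$, where $m=Y(\cdot,1)-w$ has compact support. For every function $f$ on $D$,
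\begin{equation}\label{mass}
\int_Dfm\,dq=\int_{-1}^1\int_Dw\,(f\circ\phi_\nu-f)\,dq\,d\nu .
\end{equation}
In particular $\int m=0$, so $m=\dv N$ for a compactly supported field $N$ on $D$. Let $\rho(y)$ be a cutoff equal to $1$ for $y\le y_0/3$ and to $0$ for $y\ge2y_0/3$. The field $\zeta=\rho m\,\partial_y-\rho'N$ is divergence free. On the region $\nu\ge1$ we replace $\Phi_h$ by the time $h$ flow of $\zeta$, which agrees with it for $y\le y_0/4$. Now $\Phi_h$ is compactly supported in the box. Deforming $\phi_\nu$ to the identity in this construction shows that $\Phi_h\in\mathcal D$.

The change in energy is $\frac12\int\big(|\partial_t\Phi_h|^2-|B_0|^2\big)$ over the box. The layer $|\nu|\le1$ has volume $O(h)$. There $\partial_t\Phi_h=(\partial_t\phi_\nu,O(h))$, because $\nu$ does not depend on $t$. So the layer contributes
\[
h\int_{-1}^1\int_Dw\,\big(\tfrac12|\partial_t\phi_\nu|^2-\tfrac12|B_0|^2\big)\,dq\,d\nu+O(h^2).
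\]
The region $\nu\ge1$ contributes $h\int_{y>0}\langle B_0,\nabla_{B_0}\zeta\rangle+O(h^2)$. Since $\nabla_{B_0}B_0=\nabla\Pi$, the integrand equals $\partial_t\langle B_0,\zeta\rangle-\dv(\Pi\zeta)$, whose integral is $\int_D\Pi\,m\,dq$. By (\ref{mass}), the total change is $h\int wG\,da+O(h^2)$.

Finally, $\Phi_{h*}B_0-B_0$ is bounded, and it is $O(h)$ outside a set of volume $O(h)$.
\end{pf}

\section{Examples}\label{examples}

\subsection{Equilibria with a small pressure gradient}

Let $e_1(s),e_2(s)$ be the basis of $\mathbb R^2$ dual to $b(s),b'(s)$. Let $\Gamma$ be the larger of the maxima on $M$ of $|e_1\cdot d\theta|$ and $|e_2\cdot d\theta|$.

\begin{proposition}
If $\sup|p'|<1/(6\Gamma^2)$, then the flux tube condition holds. For such equilibria, and in particular for force-free ones, the strict energy principle implies Lyapunov stability.
\end{proposition}

\begin{pf}
Choose $t>0$ with $\sup|p'|\le3t<1/(6\Gamma^2)$. Put $\Lambda_\sigma=B_0^\flat+z\cdot d\theta$, where
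\[
z=\big(p(s)-p(\sigma)-t(s-\sigma)^2\big)e_1(s)-2t(s-\sigma)e_2(s).
\]
Condition {\bf (a)} is clear. We have $b\cdot\partial_sz=\partial_s(b\cdot z)-b'\cdot z=p'$. Hence $i_{B_0}d\Lambda_\sigma=dp-(b\cdot\partial_sz)\,ds=0$. Finally,
\[
|\Lambda_\sigma|^2=|B_0|^2+2b\cdot z+|z\cdot d\theta|^2\le n_\sigma^2-(2t-36\Gamma^2t^2)(s-\sigma)^2,
\]
and $2t-36\Gamma^2t^2>0$.
\end{pf}

\subsection{Plane current sheets}

Give $[0,1]\times\mathbb T^2$ the flat metric. Every field $B_0=b(s)\cdot\partial_\theta$ is then an equilibrium, with $p=-\frac12|b|^2$.

\begin{proposition}
If $\det(b,b')\neq0$, this equilibrium is Lyapunov stable, whatever the size of its current and pressure gradient.
\end{proposition}

\begin{pf}
Here $n_\sigma=|b(\sigma)|$. Put $\Lambda_\sigma=(b(\sigma)+tz)\cdot d\theta$, where
\[
z=-\int_\sigma^s\frac{\det(b(\sigma),b(\tau))}{\tau-\sigma}\,b^\perp(\tau)\,d\tau .
\]
Conditions {\bf (a)} and {\bf (b)} are clear. We have $|z|\le C|s-\sigma|$ and
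\[
b(\sigma)\cdot z=-\int_\sigma^s\frac{\det(b(\sigma),b(\tau))^2}{\tau-\sigma}\,d\tau\le-c(s-\sigma)^2 .
\]
So {\bf (c)} holds for small $t>0$.

For states of defect zero, (\ref{c1}) and (\ref{c2}) give $E(B)-E(B_0)=\frac12\|B-b(\psi)\cdot\partial_\theta\|^2$. Hence $Q(v,y)=\frac12\|v-yb'\cdot\partial_\theta\|^2$ on $\mathcal T$. If this vanishes, then $v^s=0$. As in the proof of Lemma~\ref{density} we get $y=0$, and so $v=0$. Thus (\ref{positive}) holds, and Remark~\ref{remarks}{\bf (i)} applies.
\end{pf}

\subsection{The screw pinch}

\subsubsection{Description of the system}

In cylindrical coordinates $(r,\vartheta,z)$, let $M_L$ be the region $0<r_1\le r\le r_2$ with $z$ taken modulo $L$. Consider
\[
B_0=B_z(r)\big(\mu(r)\,\partial_\vartheta+\partial_z\big),\qquad B_z>0,\quad\mu'\ne0 .
\]
This is an equilibrium, with $\Pi'=-r\mu^2B_z^2$. It is sheared, with $s$ an affine function of $r^2$, and $b$ is injective. The sign of $\delta W$ is decided by Newcomb's ordinary differential equations~\cite{newcomb}. We label the flux surfaces by their radius $\varrho$, so that $n_\varrho^2=2(\Pi(r)-p(\varrho))$.

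\subsubsection{Reduction of the flux tube condition}

For a function $f(r)$ put
\[
\Lambda[f]=\frac{f'}{\mu'}\,d\vartheta+\Big(f-\mu\frac{f'}{\mu'}\Big)dz .
\]
If $f$ is smooth, then $i_{B_0}d\Lambda[f]=0$. Let $f_\varrho=|B_0(\varrho)|^2/B_z(\varrho)$.

\begin{definition}
The {\bfi tube margin} $\mathfrak m$ is the supremum of the real numbers $\alpha$ with the following property. For every $\varrho\in[r_1,r_2]$ there is a Lipschitz function $f$ on $[r_1,r_2]$ with $f(\varrho)=f_\varrho$ and
\begin{equation}\label{ode}
\Big(\frac{f'}{r\mu'}\Big)^2+\Big(f-\mu\frac{f'}{\mu'}\Big)^2\le n_\varrho^2-\alpha(r-\varrho)^2\quad\text{almost everywhere}.
\end{equation}
\end{definition}

The left side of (\ref{ode}) is $|\Lambda[f]|^2$. The margin does not depend on $L$.

\begin{lemma}\label{smoothing}
If $\mathfrak m>0$, then Suydam's inequality $\frac18rB_z^2\mu'^2+\mu^2p'>0$ and the flux tube condition both hold.
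\end{lemma}

\begin{pf}
Fix $\varrho$, put $x=r-\varrho$, and write
\[
f=B_z(\varrho)\big(1+\varrho^2\mu(\varrho)\mu(r)\big)+w .
\]
For $w=0$ the form $\Lambda[f]$ has constant coefficients and equals $B_0^\flat$ at $r=\varrho$. The function $H_\varrho(r,w,w')=|\Lambda[f]|^2-n_\varrho^2$ is convex in $(w,w')$. With $I=r^4\mu^2B_z^2$ we have $H_\varrho(r,0,0)=2\int_\varrho^r(I(t)-I(\varrho))t^{-3}dt$. Expanding,
\begin{equation}\label{expansion}
H_\varrho=\frac{I'}{\varrho^3}x^2+2B_zw-2B_z\Big(1+\frac{2\mu}{\varrho\mu'}\Big)xw'+\frac{1+\varrho^2\mu^2}{(\varrho\mu')^2}w'^2+\cdots .
\end{equation}
The coefficients are evaluated at $\varrho$, and the remainder is $O(|x|^3+|x|w'^2+|ww'|+w^2)$.

For $w=\frac12\kappa x^2$ this gives $H_\varrho=h_\varrho(\kappa)x^2+O(|x|^3)$, where $h_\varrho$ is a convex quadratic polynomial. Force balance reads
\[
(1+r^2\mu^2)I'/r^3=4\mu^2B_z^2+2r\mu\mu'B_z^2-2r\mu^2p' .
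\]
Therefore
\begin{equation}\label{suydam}
\min_\kappa h_\varrho=\frac{I'}{\varrho^3}-\frac{B_z^2(\varrho\mu'+4\mu)^2}{4(1+\varrho^2\mu^2)}
=-\frac{2\varrho}{1+\varrho^2\mu^2}\Big(\frac18\varrho B_z^2\mu'^2+\mu^2p'\Big).
\end{equation}

Fix $0<\alpha<\mathfrak m$. Let $w$ be Lipschitz with $w(\varrho)=0$ and $H_\varrho\le-\alpha x^2$. By (\ref{expansion}), $|w'|\le C(|x|+|w|^{1/2})$ near $\varrho$. Hence $w=O(x^2)$ and $w'=O(x)$. Divide (\ref{expansion}) by $x^2$ and average with respect to $dx/x$ over $e^{-2N}\le|x|\le e^{-N}$, on one side of $\varrho$. The averages of $w'/x$ and $2w/x^2$ differ by $O(1/N)$, since their difference is $x(w/x^2)'$. Jensen's inequality and $N\to\infty$ give $\min h_\varrho\le-\alpha$. By (\ref{suydam}), this proves Suydam's inequality.

Let $\kappa(\varrho)$ be the minimizer, which is smooth in $\varrho$, and put $w_\varrho=\frac12\kappa(\varrho)x^2$. There is $x_0>0$, independent of $\varrho$, such that $w_\varrho$ satisfies $H_\varrho\le-\frac12\alpha x^2$ for $|x|\le x_0$. We now glue $w_\varrho$ to $w$. Take a cutoff $\rho(x)\in[0,1]$ that vanishes near $0$, equals $1$ for $|x|\ge x_0$, and satisfies $|x\rho'|\le\tau$. Put $g=\rho\,(w-w_\varrho)$. The value and the derivative of $w_\varrho+g$ form a convex combination of those of $w_\varrho$ and $w$, up to an error $O(\tau|x|)$ in the derivative. On these arguments $\partial H_\varrho/\partial w'=O(|x|)$. So for small $\tau$ the function $w_\varrho+g$ satisfies $H_\varrho\le-\frac14\alpha x^2$ everywhere.

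Mollify $g$, with the kernel shifted inwards near the walls. By convexity and continuity we get a smooth $g$, still zero near $\varrho$, such that $w_\varrho+g$ satisfies $H_\varrho\le-cx^2$. For $\tilde\varrho$ close to $\varrho$, the function $w_{\tilde\varrho}+g$ then satisfies $H_{\tilde\varrho}\le-c(r-\tilde\varrho)^2$. Near $\varrho$ this holds because $g=0$, and elsewhere it holds by continuity. A partition of unity in $\tilde\varrho$ and convexity now give a family as in Definition~\ref{tube}.
\end{pf}

\subsubsection{Energy minima and their stability}

\begin{theorem}\label{pinch}
Consider a screw pinch as above.
\begin{description}
\item[(i)] Suppose that $\mathfrak m>0$ and that the strict energy principle holds on $M_L$. Then $B_0$ is a strict $L^2$ local minimum of $E$ on its orbit, and it is Lyapunov stable on $M_L$.
\item[(ii)] If $\delta W$ takes a negative value on $M_L$, then $B_0$ is not an $L^2$ local minimum of $E$ on its orbit. If $\mathfrak m<0$, the same is true for every sufficiently large $L$.
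\end{description}
\end{theorem}

\begin{pf}
Part {\bf (i)} follows from Lemma~\ref{smoothing}, Theorem~\ref{main} and Remark~\ref{remarks}{\bf (ii)}. The first claim in {\bf (ii)} is immediate. Suppose that $\mathfrak m<0$. Then for some $\varrho$ the inequality (\ref{ode}) with $\alpha=0$ has no solution with $f(\varrho)=f_\varrho$ on one of the two sides of $\varrho$. We treat the side $[\varrho,r_2]$; the other is handled in the same way.

{\it Duality.} For a function $\ell(r)$ put $\mathsf D\ell=(\mu\ell)'\partial_\vartheta+\ell'\partial_z$. We claim that either $n_\varrho^2<0$ somewhere, or there is a smooth $\ell$ with $\ell(r_2)=0$ and
\begin{equation}\label{dual}
\int_\varrho^{r_2}n_\varrho|\mathsf D\ell|\,dr<f_\varrho\,\ell(\varrho).
\end{equation}
Otherwise the linear functional $\mathsf D\ell\mapsto-f_\varrho\ell(\varrho)$ is dominated by the seminorm on the left. By the Hahn--Banach theorem there is then a measurable form $\Lambda=P\,d\vartheta+Z\,dz$ with $|\Lambda|\le n_\varrho$ and $\int\Lambda(\mathsf D\ell)\,dr=-f_\varrho\ell(\varrho)$ for all such $\ell$. With $f=\mu P+Z$, this identity reads
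\[
\int_\varrho^{r_2}(P\mu'\ell+f\ell')\,dr=-f_\varrho\ell(\varrho).
\]
Thus $f'=P\mu'$, $f(\varrho)=f_\varrho$ and $\Lambda=\Lambda[f]$. This is a solution of (\ref{ode}), which is a contradiction.

The inequalities are strict, so we may assume that $\varrho$ is interior and that $\ell$ vanishes near $r_2$. Cutting $\ell$ off at its first zero $r_3$, we may also assume that $\ell>0$ on $[\varrho,r_3)$.

{\it A shorter curve.} Up to a constant factor in $a$, the coordinates
\[
a=\int rB_z\,dr,\qquad t=z/B_z,\qquad y=\vartheta-\mu z
\]
define flow boxes whose ribbons lie in the helicoid $\vartheta=\mu(r)z$. Their $t$-interval can be arbitrarily long once $L$ is large. Let $\gamma_0$ be the field line $r=\varrho$ in the helicoid. Put
\[
\tilde S(\gamma)=\int\tfrac12\big(|\dot\gamma|^2+n_\varrho^2\big)\,dt .
\]
This is $S(\gamma)$ minus $p(\varrho)$ times the duration of $\gamma$. Where $n_\varrho^2\ge0$, its infimum over the parametrizations of a given path is the weighted length $\int n_\varrho\,dl$. The infimum is attained by $\gamma_0$, whose speed is $|B_0|=n_\varrho$.

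Suppose that (\ref{dual}) holds. Replace the segment $|z|\le N\ell(\varrho)$ of $\gamma_0$ by the arch in the helicoid with the two legs $z=\mp N\ell(r)$, $\varrho\le r\le r_3$. The new curve is embedded. The segment has weighted length $2Nf_\varrho\ell(\varrho)$. The arch has weighted length
\[
2\int_\varrho^{r_3}n_\varrho\sqrt{1+N^2|\mathsf D\ell|^2}\,dr\le2N\int_\varrho^{r_3}n_\varrho|\mathsf D\ell|\,dr+C .
\]
For large $N$, a suitable parametrization of the arch therefore lowers $\tilde S$. If instead $n_\varrho^2<0$ at some interior radius, take any arch that reaches this radius and let it move very slowly there. This also lowers $\tilde S$.

The detour changes the duration by a fixed amount. Restore the duration by multiplying the speed by $1+O(1/T)$ on a further segment of $\gamma_0$ of duration $T$. The speed of $\gamma_0$ is optimal, so this changes $\tilde S$ by $O(1/T)$. For large $T$, after smoothing the corners and the speed, we obtain a curve $\gamma$ as in Theorem~\ref{necessary}. It has the same duration as $\gamma_0$, so $S(\gamma)-S(\gamma_0)=\tilde S(\gamma)-\tilde S(\gamma_0)<0$. The curve does not depend on $L$, and Theorem~\ref{necessary} applies for all large $L$.
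\end{pf}

\begin{remark}\normalfont
The pinch thus has the three conditions of the classical calculus of variations. Newcomb's criterion corresponds to that of Jacobi, and $\mathfrak m>0$ to that of Weierstrass. By (\ref{suydam}), Suydam's criterion is the infinitesimal form of the latter and corresponds to that of Legendre. For a general toroidal equilibrium we do not claim that the flux tube condition is necessary.
\end{remark}

\section{Approximate conservation laws via topological methods}\label{topology}

In this section we prove Proposition~\ref{linking}. The metric of $M$ plays no role, so we use the Euclidean norm of the coordinates. We regard $b(\sigma)$ as a horizontal vector in $\mathbb R^3$. Of $\bar\psi$ we use only that it is constant on field lines and within $\Delta$ of $s$.

The main case is that of two separated layers. Let $I_1,I_2\subset[0,1]$ be closed intervals, with $I_1$ below $I_2$ at distance $d>0$. Assume that $\det(b(\sigma),b(\tau))\ne0$ on $I_1\times I_2$. Then there is $\gamma>0$ such that
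\begin{equation}\label{skew}
|t\,b(\sigma)+t'b(\tau)|\ge\gamma(|t|+|t'|)\qquad(\sigma\in I_1,\ \tau\in I_2,\ t,t'\in\mathbb R).
\end{equation}
Let $w_1,w_2$ be smooth functions supported in $I_1,I_2$. Given a state, put
\[
X=w_1(\psi)B,\qquad Y=w_2(\psi)B,\qquad Y_0=w_2(s)B_0 .
\]
Let $\varphi_t$ be the flow of $B$, lifted to $\tilde M$. On the space of pairs $\mathcal P=(\tilde M\times\tilde M)/\mathbb Z^2$ consider the measure preserving action $T^{t,t'}(x,x')=(\varphi_tx,\varphi_{t'}x')$ of $\mathbb R^2$. The function
\[
F(x,x')=\det\big(X(x),Y(x'),K(x-x')\big)
\]
is integrable, and $\Hel(X,Y)=\int_{\mathcal P}F$. It counts, with signs, the passages of lines of the lower layer over lines of the upper layer. The first lemma says that this count vanishes for each pair of lines.

\begin{lemma}\label{pairs}
If $\Delta$ is small enough, then $\int_{\mathcal P}\rho F=0$ for every bounded measurable $T$-invariant function $\rho$.
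\end{lemma}

\begin{pf}
Let $(x,x')$ be a pair with $\sigma=\psi(x)\in I_1$ and $\tau=\psi(x')\in I_2$. On all other orbits $F$ vanishes. The lines of $B$ through $x$ and $x'$ are the images under $\Phi$ of two lines $\ell,\ell'$ of $\bar B$. The velocities of $\ell$ and $\ell'$ are within $C\Delta$ of $b(\sigma)$ and $b(\tau)$. By (\ref{skew}), $|\ell(t)-\ell'(t')|\to\infty$ as $|t|+|t'|\to\infty$. If $2\Delta<d$, then $\ell$ lies entirely below $\ell'$.

Lift an isotopy $\Phi_\nu$, $0\le\nu\le1$, from the identity to $\Phi$. It moves points by a bounded distance. The map
\[
(\nu,t,t')\longmapsto\Phi_\nu\ell(t)-\Phi_\nu\ell'(t')
\]
avoids the origin. It pulls the closed form $i_Kdz$ back to a closed form with compact support in $[0,1]\times\mathbb R^2$, which vanishes for $\nu=0$. By Stokes' theorem its integral over $\nu=1$ is zero. Up to the factor $\pm w_1(\sigma)w_2(\tau)$, that integral is
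\[
\iint F\circ T^{t,t'}(x,x')\,dt\,dt' .
\]
So $F$ has integral zero along every orbit.

Along each orbit $F$ is continuous with compact support. Hence $N=\iint|F|\circ T^{t,t'}dt\,dt'$ is finite, invariant, and positive where $F\neq0$. By Fubini's theorem and the invariance of the measure,
\[
\int\rho F=\int\frac{\rho F}{N}\iint|F|\circ T^{t,t'}dt\,dt'=\int\frac{\rho|F|}{N}\iint F\circ T^{-t,-t'}dt\,dt'=0 .
\]
\end{pf}

A passage can occur because the lower line rises or because the upper line dips. We now show that, apart from a small exceptional set, no pair of lines has passages of both kinds.

Fix $0<\kappa\le\gamma/2$ with $2\kappa+6\kappa/\gamma<d$. Let $g=|B-b(\psi)|+|s-\psi|$, so that $\|g\|\le C\eps$. Call $x$ {\bfi good} if
\[
\frac1t\int_0^tg(\varphi_{t_1}x)\,dt_1\le\kappa\qquad\text{for all }t\ne0 .
\]
Let $G\subset M$ be the set of good points and $G^c$ its complement. The function $g$ is continuous along field lines. So a good point satisfies
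\begin{equation}\label{good}
|s(x)-\psi(x)|\le\kappa,\qquad|\varphi_tx-x-t\,b(\psi(x))|\le\kappa|t|\quad\text{for all }t .
\end{equation}
The maximal ergodic inequality in $L^2$ holds with a universal constant for every measure preserving flow. It gives $|G^c|\le C\eps^2$. By H\"older's inequality,
\begin{equation}\label{bad}
\|1_{G^c}B\|_{L^{3/2}}\le C|G^c|^{2/3}+|G^c|^{1/6}\|\beta\|\le C\eps^{4/3}.
\end{equation}

Call $(x,x')$ a {\bfi passage} if $\psi(x)\in I_1$, $\psi(x')\in I_2$, $s(x)>s(x')$ and $|x-x'|\le\sqrt2$. The function $F$ vanishes except at passages.

\begin{lemma}\label{exclusion}
No orbit of $T$ contains both a passage $(x,x')$ with $x'$ good and a passage $(y,y')$ with $y$ good.
\end{lemma}

\begin{pf}
Suppose that $x=\varphi_ty$ and $y'=\varphi_{t'}x'$. Put $\sigma=\psi(y)$ and $\tau=\psi(x')$. The vector $(x-y)+(y'-x')$ equals $(x-x')+(y'-y)$, so its length is at most $3$. By (\ref{good}) it is within $\kappa(|t|+|t'|)$ of $t\,b(\sigma)+t'b(\tau)$. By (\ref{skew}), $|t'|\le6/\gamma$. Using (\ref{good}) again,
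\[
\tau-\kappa-6\kappa/\gamma\le s(y')<s(y)\le\sigma+\kappa .
\]
Since $\tau-\sigma\ge d$, this contradicts the choice of $\kappa$.
\end{pf}

\begin{lemma}\label{layers}
If $\Delta$ is small enough and $\eps\le1$, then $|\Hel(X,Y_0)|\le C\eps^{7/3}$.
\end{lemma}

\begin{pf}
The Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{hls}
\int_{\mathcal P}|V(x)|\,|V'(x')|\,|K(x-x')|\le C\|V\|_{L^{3/2}}\|V'\|_{L^{3/2}} .
\end{equation}
Let $\rho$ be the indicator function of the union of the orbits that contain a passage whose second point is good. This union is a projection of a Borel set, so it is measurable. At a passage $(x,x')$ we have $\rho=1$ if $x'$ is good. By Lemma~\ref{exclusion}, $\rho=0$ if $x$ is good. So Lemma~\ref{pairs} gives
\[
\Hel(X,1_GY)=-\int_{x,x'\in G^c}\rho F=O(\eps^{8/3}),
\]
where the last estimate uses (\ref{hls}) and (\ref{bad}).

It remains to replace $1_GY$ by $Y_0$. Both fields are supported in $s\ge\min I_2-\kappa$. So only points $x$ with $\psi(x)\in I_1$ and $s(x)\ge\min I_2-\kappa$ contribute to $\Hel(X,Y_0-1_GY)$. Such points have $s-\psi\ge d-\kappa>\kappa$, so they are not good. Moreover
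\[
\|Y_0-1_GY\|_{L^{3/2}}\le\|Y_0-Y\|+\|1_{G^c}Y\|_{L^{3/2}}\le C\eps .
\]
By (\ref{hls}) and (\ref{bad}), $|\Hel(X,Y_0-1_GY)|\le C\eps^{7/3}$.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{linking}]
First let $k(\sigma,\tau)=w_1(\sigma)w_2(\tau)$ as above. Where $w_1(\psi)\ne0$ we have $\int_\psi^sw_2b^\perp=\int_0^sw_2b^\perp$. So $R_k=\Hel(X,Y_0)$ by (\ref{flat}), and $R_k=o(\eps^2)$ by Lemma~\ref{layers}. If $I_1$ lies above $I_2$, the same holds after the reflection $s\mapsto1-s$.

Let $Z$ be the set where $\det(b(\sigma),b(\tau))=0$. It contains the diagonal. A continuous kernel supported away from $Z$ is a uniform limit of finite sums of products of the kinds just treated. By (\ref{rbound}), the proposition holds for it.

Next let $k$ vanish for $|\sigma-\tau|<\kappa_1$, where $\kappa_1>0$. Only the set $\{|\eta|\ge\kappa_1\}$ contributes to $R_k$, and it has measure at most $\eps^2/\kappa_1^2$. Hence
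\[
|R_k|\le C(\kappa_1)\,\eps^2\sup_\sigma\int_0^1|k(\sigma,\tau)|\,d\tau .
\]
The direction of $b$ turns at a rate bounded away from zero. So for each $\sigma$, the set of $\tau$ with $|\det(b(\sigma),b(\tau))|\le\alpha$ has measure $O(\alpha)$, uniformly in $\sigma$. Split $k$ into a part supported in this neighborhood of $Z$ and a part supported away from $Z$. Then $\limsup|R_k|/\eps^2\le C\alpha$ for every $\alpha>0$, and the proposition holds for $k$.

Finally, a continuous kernel that vanishes on the diagonal is a uniform limit of kernels that vanish near it. One more application of (\ref{rbound}) completes the proof.
\end{pf}

\end{document}
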